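\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Sample compression needs more than VC dimension many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the conjecture that every class of VC dimension $d$ has a labeled sample compression scheme of size $d$. For every $d \ge 10$ we construct a finite class of binary classifiers of VC dimension $d$ for which every scheme has size at least $\lfloor 11d/10 \rfloor$. The reconstruction function is arbitrary: we do not assume that the scheme is proper or stable. The bound also holds if the scheme is given any fixed finite amount of side information, and a single countable class defeats all such amounts. For $d = 10$ the obstruction appears on samples of $24$ examples. The proof combines an explicit construction, based on rectangles of equal area and different shapes, with Ramsey's theorem. The weaker conjecture that size $O(d)$ is sufficient remains open.
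\end{abstract}

\section{Introduction}
Two basic measures of the complexity of a class of classifiers are its VC dimension and the size of its smallest sample compression scheme. The first counts the points that the class can label in all possible ways. The second, introduced by Littlestone and Warmuth \cite{Littlestone86}, counts the examples that have to be kept in order to recover the labels of an entire sample. Both control the learning rates. For instance, Zhivotovskiy \cite{Zhivotovskiy17} obtained optimal and almost optimal risk bounds from compression schemes that are stable under the removal of examples, and this approach later led to the optimal bound for the hard margin SVM \cite{Bousquet20}. It is therefore natural to ask how the two measures are related.

In many examples a class of VC dimension $d$ has a scheme of size $d$. This is known for maximum classes \cite{Floyd95}, finite intersection-closed classes \cite{Helmbold90, Floyd95}, classes of VC dimension one \cite{BenDavid98} and extremal classes \cite{MoranWarmuth16}. The question whether it is always the case goes back to Floyd and Warmuth \cite{Floyd95} and is the subject of Warmuth's open problem \emph{Compressing to VC dimension many points} \cite{Warmuth03}. We call the positive answer the \emph{exact form} of the sample compression conjecture. The \emph{linear form} asks only for size $O(d)$.

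The first general upper bound in terms of $d$ alone, namely $2^{O(d)}$, is due to Moran and Yehudayoff \cite{MoranYehudayoff16}. Recently Cai et al.\ \cite{Cai26} reduced it to $O(d^2\log^2 d)$, and improvements to $O(d^2)$ are reported in \cite{HannekeShaeiri26}. On the other side, lower bounds larger than $d$ were known only for restricted schemes: unlabeled \cite{Palvolgyi20}, stable \cite{Benevides26} or proper \cite{HannekeShaeiri26}. As recorded in \cite{Cai26}, no class of binary classifiers was known to require more than $d$ labeled examples. The difficulty is that an unrestricted scheme may output any function whatsoever, and may use its choice of examples as a code. In this paper we give such a class.

\subsection*{Main contributions of the paper}
\begin{itemize}
\item We show that the exact form of the sample compression conjecture is false. There is a finite class of VC dimension $10$ with no labeled sample compression scheme of size $10$.
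\item We show that the gap grows linearly. For every $d \ge 10$ the size $\lfloor 11d/10\rfloor$ may be necessary (Theorem \ref{main}).
\item We show that side information does not repair the conjecture. For every $d \ge 10$ there is one countable class for which this many examples are necessary, however large the finite set of additional messages is (Corollary \ref{countable}).
\end{itemize}
Our results do not decide the linear form of the conjecture. We discuss this, together with the origins of our techniques, in Section \ref{applications}.

\section{Notation}
We denote the domain by $\X$ and the set of labels by $\Y = \{0, 1\}$. A \emph{class} is a set $\F \subseteq \Y^{\X}$. The indicator of an event $A$ is $\Ind[A]$, and for a positive integer $n$ we write $[n] = \{0, \ldots, n - 1\}$. A finite set $W \subseteq \X$ is \emph{shattered} by $\F$ if every function from $W$ to $\Y$ is the restriction of a member of $\F$. The \emph{VC dimension} of $\F$ is the largest size of a shattered set. The \emph{product} of several classes with disjoint domains consists of all functions on the union of the domains whose restriction to each domain belongs to the corresponding class. Its VC dimension is the sum of the VC dimensions of the factors.

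A \emph{sample} is a finite set $S \subseteq \X \times \Y$ of \emph{examples}. A function $h$ is \emph{consistent} with $S$ if $h(x) = y$ for all $(x, y) \in S$. The sample is \emph{realizable} if some $f \in \F$ is consistent with it.

\begin{definition}[Sample compression schemes \cite{Littlestone86, Floyd95}]
\label{scheme}
A \emph{sample compression scheme of size $k$ with $M$ tags} for $\F$ is a pair of functions $(\kappa, \rho)$. The compression function $\kappa$ maps every realizable sample $S$ to a sequence of at most $k$ examples from $S$ together with a tag from $[M]$. The reconstruction function $\rho$ maps every sequence of at most $k$ examples and every tag to a function from $\X$ to $\Y$. It is required that $\rho(\kappa(S))$ is consistent with $S$ for every realizable $S$.
\end{definition}

The tag is the side information, and it is not counted in the size. The schemes of \cite{Floyd95, Warmuth03, Zhivotovskiy17} keep an unordered set of examples and have no side information, so they are a special case with $M = 1$.

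The only external result that we use is the product form of Ramsey's theorem. By a \emph{pair} from a set we mean a two-element subset of it.

\begin{lemma}[Product Ramsey theorem {\cite[Section 5.1]{Graham90}}]
\label{ramsey}
For all positive integers $\ell$ and $c$ there is an integer $R = R(\ell, c) \ge 3$ with the following property. If all $\ell$-tuples of pairs from $[R]$ are colored with at most $c$ colors, then there are three-element sets $H_1, \ldots, H_\ell \subseteq [R]$ such that all tuples of pairs $(P_1, \ldots, P_\ell)$ with $P_i \subset H_i$ have the same color.
\end{lemma}

\section{A class of VC dimension ten}
\label{class}
We start with an informal description. The domain has three blocks arranged in a cycle. In each block a classifier has two threshold parameters and a key, and each of these nine parameters will cost the scheme one example. In each block there is also a \emph{level}, which is the scale at which the two thresholds are placed. The first nine examples say nothing about the levels. The levels are tested by additional points called \emph{links}: a link is attached to a level of its own block and tests the level of the next block. One more example reveals at most two of the three levels, so the scheme will need two more. However, the links will add only one to the VC dimension, because suitable labels of a link and two thresholds determine the level of their block.

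Fix integers $n \ge 2$, $q \ge 3$ and $N \ge 2$. A \emph{level} is a number $r \in [n]$, and we put
\[
\lambda_1(r) = r, \qquad \lambda_2(r) = n - 1 - r.
\]

\begin{definition}[Boxes and admissible points]
A \emph{box of level $r$} is an open rectangle
\[
e = \big(A_1(e), B_1(e)\big) \times \big(A_2(e), B_2(e)\big),
\]
where for $s = 1, 2$ the number $A_s(e) \in [q^n]$ is a multiple of $q^{\lambda_s(r) + 1}$ and $B_s(e) = A_s(e) + q^{\lambda_s(r) + 1}$. The set of the boxes of all levels is denoted by $E$. A point $\theta = (\theta_1, \theta_2) \in [q^n]^2$ is \emph{admissible at level $r$} if $\theta_s$ is a multiple of $q^{\lambda_s(r)}$ for $s = 1, 2$.
\end{definition}

\begin{lemma}
\label{boxes}
If a point is admissible at level $r$ and lies in a box, then this box has level $r$. In particular, an admissible point lies in at most one box.
\end{lemma}
\begin{proof}
Let the point be $\theta$ and let the box have level $r'$. The number $\theta_s$ lies strictly between two consecutive multiples of $q^{\lambda_s(r') + 1}$ and is itself a multiple of $q^{\lambda_s(r)}$. Thus $\lambda_s(r) \le \lambda_s(r')$. For $s = 1$ this gives $r \le r'$, and for $s = 2$ it gives $r \ge r'$. The second claim follows since distinct boxes of the same level are disjoint.
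\end{proof}

\begin{definition}[The class $\G$]
\label{defclass}
A \emph{state} is a triple $(r, \theta, w)$, where $r$ is a level, $\theta$ is admissible at level $r$, and $w$ is a function from $E$ to $[N]$. The domain of $\G$ is the disjoint union of three \emph{blocks} $\X_0, \X_1, \X_2$, with indices taken modulo $3$. A point $x \in \X_j$ is specified by a row of the table below, the data listed in this row, and an arbitrary function $u_x : D(x) \to [N]$, which we call the \emph{word} of $x$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
Kind & Data & The set $D(x)$ & Inequalities \\
\hline
key & none & $E$ & none \\
threshold & $s \in \{1, 2\}$, $p \in [q^n]$ & $\{e \in E: B_s(e) \le p\}$ & $\theta_{j, s} > p$ \\
link & $e \in E$, $\sigma \in [n]$ & $E \setminus \{e\}$ & $\theta_{j, 1} > A_1(e)$, $\theta_{j, 2} > A_2(e)$, $r_{j + 1} \ge \sigma$ \\
\hline
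\end{tabular}
\end{center}
We call $s$ the \emph{axis} and $p$ the \emph{position} of a threshold. Any three states $(r_j, \theta_j, w_j)$, $j = 0, 1, 2$, define a classifier $f$ as follows: for $x \in \X_j$ we have $f(x) = 1$ if and only if $w_j$ agrees with $u_x$ on $D(x)$ and the inequalities of $x$ hold. The class $\G = \G(n, q, N)$ consists of all these classifiers and the zero function.
\end{definition}

We first describe how a shattered set can meet one block.

\begin{lemma}[Shattered sets in one block]
\label{oneblock}
Let $W \subseteq \X_j$ be shattered by $\G$. Then $|W| \le 4$. If $|W| = 4$, then $W = \{y_1, y_2, x, z\}$, where $x$ is a link with some data $(e, \sigma)$, and the following holds for every $f \in \G$.
\begin{enumerate}
\item[\textup{(a)}] If $f(x) = 1$ and $f(y_1) = f(y_2) = 0$, then $r_j$ is the level of $e$.
\item[\textup{(b)}] If $f(y_1) = f(y_2) = f(z) = 1$, then $f(x) = \Ind[r_{j + 1} \ge \sigma]$.
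\end{enumerate}
Here $r_j$ and $r_{j + 1}$ are the levels in any triple of states defining $f$.
\end{lemma}
\begin{proof}
Assume that $|W| \ge 4$. All classifiers in this proof are equal to one at some point, so they are defined by states. Some classifier is equal to one on all of $W$. Let $w^*$ be its function $w_j$. Then the word of every point of $W$ is a restriction of $w^*$. For a classifier $f$ put
\[
\Delta(f) = \{e \in E: w_j(e) \neq w^*(e)\}.
\]
For $v \in W$ we have $f(v) = 1$ if and only if $\Delta(f) \cap D(v) = \emptyset$ and the inequalities of $v$ hold. In particular,
\begin{equation}
\label{link}
\text{if $f$ is equal to one on a link of $W$ with box $e$, then } \Delta(f) \subseteq \{e\}.
\end{equation}

\emph{Step 1.} The set $W$ contains at most one key, since the word of this key is $w^*$. It contains at most one threshold on each axis. Indeed, if two thresholds $y, y'$ on the same axis have positions $p \le p'$, then $D(y) \subseteq D(y')$, so $f(y') = 1$ implies $f(y) = 1$. In the same way, by comparing the values of $\sigma$, we see that $W$ contains at most one link with any given box.

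In the next two steps we show that $W = \{y_1, y_2, x, z\}$, where $y_s$ is a threshold on the axis $s$ at some position $p_s$, the point $x$ is a link with some data $(e, \sigma)$, and
\begin{equation}
\label{inside}
A_s(e) < p_s < B_s(e) \quad \text{for } s = 1, 2,
\end{equation}
\begin{equation}
\label{pinned}
f(y_1) = f(y_2) = f(z) = 1 \quad \text{implies} \quad \Delta(f) = \emptyset.
\end{equation}

\emph{Step 2.} Assume that $W$ contains a key $z$. Take $f$ that vanishes at $z$ and is equal to one on the rest of $W$. Then $\Delta(f) \neq \emptyset$, so by \eqref{link} all links in $W$ have the same box. By Step 1 the set $W$ consists of $z$, one link $x$ with some box $e$, and two thresholds $y_1, y_2$. Moreover, $\Delta(f) = \{e\}$. Since $f(y_s) = 1$, we have $e \notin D(y_s)$, that is, $p_s < B_s(e)$.

Now take $g$ with $g(x) = 1$ and $g(y_1) = g(y_2) = 0$. By \eqref{link} the set $\Delta(g)$ does not meet $D(y_s)$, so it is the inequality of $y_s$ that fails for $g$. Thus the state of $g$ satisfies $A_s(e) < \theta_{j, s} \le p_s$. This proves \eqref{inside}. The implication \eqref{pinned} holds because $D(z) = E$.

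\emph{Step 3.} Assume that $W$ contains no key. Then it contains at least two links. For $v \in W$ let $f_v$ be a classifier that vanishes at $v$ and is equal to one on the rest of $W$.

Suppose that there are at least three links. Then each $f_v$ is equal to one on two links with distinct boxes, and $\Delta(f_v) = \emptyset$ by \eqref{link}. Hence $f_v$ violates an inequality of $v$. Each inequality is a lower bound on one of the three numbers $\theta_{j, 1}, \theta_{j, 2}, r_{j + 1}$. Since $|W| \ge 4$, there are distinct $v, v' \in W$ for which the violated inequalities concern the same number. As $f_v(v') = 1$, the lower bound of $v$ is strictly stronger than that of $v'$. As $f_{v'}(v) = 1$, the opposite is also true. This is a contradiction.

Therefore, $W$ consists of two thresholds $y_1, y_2$ and two links $x, z$, with data $(e, \sigma)$ and $(e', \sigma')$, where $e \neq e'$. Take $g$ that is equal to one on both links and vanishes on both thresholds. Then $\Delta(g) = \emptyset$, and the state of $g$ satisfies
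\begin{equation}
\label{between}
\max\{A_s(e), A_s(e')\} < \theta_{j, s} \le p_s \quad \text{for } s = 1, 2.
\end{equation}
If the point $p = (p_1, p_2)$ belonged to both $e$ and $e'$, then by \eqref{between} so would the admissible point $\theta_j$, contrary to Lemma \ref{boxes}. Exchanging the names of the links if necessary, we may assume that $p \notin e'$. By \eqref{between} this means that $p_s \ge B_s(e')$ for some $s$, that is, $e' \in D(y_s)$. Hence $D(y_s) \cup D(z) = E$, which gives \eqref{pinned}.

It remains to show that $p \in e$. Otherwise \eqref{pinned} holds also with $x$ in place of $z$, and therefore $\Delta(f_x) = \Delta(f_z) = \emptyset$. Both $f_x$ and $f_z$ are equal to one on the thresholds, so by \eqref{between} they satisfy all the inequalities of the two links that concern $\theta_j$. Then $f_x$ has $\sigma' \le r_{j + 1} < \sigma$, while $f_z$ has $\sigma \le r_{j + 1} < \sigma'$. This is impossible, and \eqref{inside} follows.

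\emph{Step 4.} Let $f$ be as in (a). By \eqref{link} and \eqref{inside} the set $\Delta(f)$ does not meet $D(y_s)$. Hence $A_s(e) < \theta_{j, s} \le p_s < B_s(e)$ for $s = 1, 2$. Thus $\theta_j \in e$, and (a) follows from Lemma \ref{boxes}. Let $f$ be as in (b). Then $\Delta(f) = \emptyset$ by \eqref{pinned}, and $\theta_{j, s} > p_s > A_s(e)$ by \eqref{inside}. The only remaining condition for $f(x) = 1$ is $r_{j + 1} \ge \sigma$, which proves (b).
\end{proof}

\begin{proposition}
\label{vc}
For all $n \ge 2$, $q \ge 3$ and $N \ge 2$ the VC dimension of $\G(n, q, N)$ is equal to $10$.
\end{proposition}
\begin{proof}
Suppose that a set $W$ of $11$ points is shattered. By Lemma \ref{oneblock} it has at most four points in each block, so it has exactly four points in at least two blocks. Any two of the three blocks are consecutive, and we may call these two $\X_j$ and $\X_{j + 1}$. Let $y_1, y_2, x, z$ and $y'_1, y'_2, x', z'$ be the points of $W$ in them, named as in Lemma \ref{oneblock}. Consider the classifiers with
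\[
f(y_1) = f(y_2) = f(z) = 1, \qquad f(x') = 1, \qquad f(y'_1) = f(y'_2) = 0.
\]
By (a), applied to $\X_{j + 1}$, all of them have the same level $r_{j + 1}$. By (b), applied to $\X_j$, all of them give the same label to $x$. So $W$ is not shattered.

We now exhibit a shattered set of $10$ points, all with zero words. Let $e = (0, q) \times (0, q^n)$, which is a box of level $0$. In $\X_0$ take the key, the link with data $(e, 1)$, and the thresholds at the positions $p_1 = 1$ and $p_2 = q^{n - 1}$ on the two axes. In each of $\X_1$ and $\X_2$ take the key and the two thresholds at the position $0$. For these last four thresholds the set $D$ is empty.

Put $r_0 = r_2 = 0$ and let each $w_j$ vanish outside $e$. Then $w_j(e) \in \{0, 1\}$ decides the label of the key of $\X_j$. The value $\theta_{0, s} \in \{p_s, 2p_s\}$ decides the label of the threshold of $\X_0$ on the axis $s$. For $j = 1, 2$ the same role is played by $\theta_{j, s} \in \{0, q^{n - 1}\}$, and these choices are admissible at every level. Finally, $r_1 \in \{0, 1\}$ decides the label of the link. None of these ten choices affects the other nine labels.
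\end{proof}

\section{The lower bound for sample compression schemes}
\label{lower}
Write $d = 10t + m$, where $t \ge 1$ and $0 \le m \le 9$, so that $\lfloor 11d/10 \rfloor = 11t + m$. Let $\F = \F(d, n, q, N)$ be the product of $t$ copies of $\G(n, q, N)$ and $m$ copies of the class on $[N]$ formed by the indicators of single points and the zero function. By Proposition \ref{vc} the VC dimension of $\F$ is $d$. From now on $j$ ranges over all $3t$ blocks, and $j + 1$ denotes the next block in the same copy of $\G$.

Our hard samples are described by the following \emph{coordinates}:
\begin{itemize}
\item a \emph{level coordinate} $j$ for each block, with range $[n]$;
\item a \emph{digit coordinate} $(j, s, i)$ for each block, each $s \in \{1, 2\}$ and each $i \in [n]$, with range $[q]$;
\item a \emph{key coordinate} $(j, e)$ for each block and each $e \in E$, with range $[N]$;
\item a \emph{singleton coordinate} for each of the last $m$ factors, with range $[N]$.
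\end{itemize}
A \emph{configuration} $\pi$ assigns to each coordinate $\alpha$ a pair $\lo(\alpha) < \hi(\alpha)$ from its range.

Given $\pi$, put $r_j = \lo(j)$ and $p_{j, s} = \sum_{i \in [n]} \lo(j, s, i) q^i$. In what follows the digit $i$ of a number is the coefficient of $q^i$ in its base $q$ expansion. Let $p'_{j, s}$ be obtained from $p_{j, s}$ by replacing the digit $\lambda_s(r_j)$ with $\hi(j, s, \lambda_s(r_j))$. Let $\theta_{j, s}$ be obtained from $p'_{j, s}$ by replacing all digits $i < \lambda_s(r_j)$ with zeros. Let $e_j$ be the box of level $r_j$ for which $A_s(e_j)$ is obtained from $p_{j, s}$ by replacing all digits $i \le \lambda_s(r_j)$ with zeros. Then $\theta_j$ is admissible at level $r_j$ and
\begin{equation}
\label{order}
A_s(e_j) \le p_{j, s} < \theta_{j, s} \le p'_{j, s} < B_s(e_j).
\end{equation}
Finally, put $w_j(e) = \lo(j, e)$, and let $w'_j$ be obtained from $w_j$ by replacing its value at $e_j$ with $\hi(j, e_j)$.

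\begin{definition}[The sample $S_\pi$]
The sample $S_\pi$ is divided into $12t + m$ \emph{slots}, each with one example labeled $1$ and one example labeled $0$. Block $j$ has one key slot, two threshold slots and one link slot, and each singleton coordinate $\alpha$ has one slot in its factor.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\hline
Slot & The point labeled $1$ & The point labeled $0$ \\
\hline
key & word $w_j$ & word $w'_j$ \\
threshold on the axis $s$ & position $p_{j, s}$ & position $p'_{j, s}$ \\
link & data $(e_j, \lo(j + 1))$ & data $(e_j, \hi(j + 1))$ \\
singleton & $\lo(\alpha)$ & $\hi(\alpha)$ \\
\hline
\end{tabular}
\end{center}
The word of each threshold and each link $x$ in block $j$ is the restriction of $w_j$ to $D(x)$.
\end{definition}

By \eqref{order} the sample $S_\pi$ is realized by the states $(r_j, \theta_j, w_j)$ and the indicators of the points $\lo(\alpha)$. Again by \eqref{order},
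\begin{equation}
\label{hidden}
e_j \notin D(x) \quad \text{for all thresholds and links $x$ of $S_\pi$ in block $j$.}
\end{equation}
An \emph{index} $(a, y)$ consists of a slot $a$ and a label $y$. We denote the corresponding point of $S_\pi$ by $x_\pi(a, y)$. Observe that the number of indices is $24t + 2m$, whatever the values of $n$, $q$ and $N$ are.

The next lemma shows that any fewer than $11t + m$ indices can be shared by two contradictory samples.

\begin{lemma}[Contradictory samples]
\label{exchange}
For each coordinate $\alpha$ let $H_\alpha$ be a three-element subset of its range, and let $\Pi$ be the set of configurations that assign to every $\alpha$ a pair from $H_\alpha$. For every set $K$ of fewer than $11t + m$ indices there are $\pi, \pi' \in \Pi$ and a slot $a$ such that
\[
x_\pi(b, y) = x_{\pi'}(b, y) \ \text{ for all } (b, y) \in K, \qquad x_\pi(a, 1) = x_{\pi'}(a, 0).
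\]
\end{lemma}
\begin{proof}
We call the two largest elements of $H_\alpha$ the \emph{upper pair} and the two smallest elements the \emph{lower pair}. The middle element of $H_\alpha$ is $\lo(\alpha)$ for the upper pair and $\hi(\alpha)$ for the lower pair.

We call the $9t + m$ slots other than the link slots \emph{basic}. In a given configuration the two points of a basic slot differ because of one coordinate, which we call the \emph{active coordinate} of the slot. It is $(j, e_j)$ for a key slot, $(j, s, \lambda_s(r_j))$ for a threshold slot, and the singleton coordinate for a singleton slot.

\emph{Case 1. Some basic slot $a$ has no index in $K$.} Let $\pi$ assign the upper pair to every coordinate, and let $\pi'$ be obtained from $\pi$ by assigning the lower pair to the active coordinate of $a$. This changes no level $r_j$. It changes no box $e_j$, since $A_s(e_j)$ depends only on the digits $i > \lambda_s(r_j)$. It changes no word of a threshold or a link outside the slot $a$, by \eqref{hidden}. Hence all points outside the slot $a$ are unchanged. Both $x_\pi(a, 1)$ and $x_{\pi'}(a, 0)$ use the middle element at the active coordinate, and they use the same values at all other coordinates. Thus, they are equal.

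\emph{Case 2. Every basic slot has an index in $K$.} Then $K$ has fewer than $11t$ indices in the $t$ copies of $\G$, so it has at most $10$ indices in one of the copies. This copy has nine basic slots. Therefore, in two of its three blocks, $K$ has exactly one index in each basic slot and no index in the link slot. These two blocks are consecutive, and we call them $j - 1$ and $j$. Let $a$ be the link slot of block $j - 1$.

Both $\pi$ and $\pi'$ assign the upper pair to all coordinates that do not belong to block $j$. At the level coordinate $j$, the configuration $\pi$ has the upper pair and $\pi'$ has the lower pair. We complete each of the two configurations by the same rule. First, for each threshold slot of block $j$ whose index in $K$ has label $0$, we assign the lower pair to its active coordinate. All other digit coordinates of block $j$ get the upper pair. This determines $e_j$. Second, if the index in $K$ of the key slot of block $j$ has label $0$, we assign the lower pair to $(j, e_j)$. All other key coordinates of block $j$ get the upper pair.

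We check that the points indexed by $K$ are the same for $\pi$ and $\pi'$. In both configurations the key of block $j$ indexed by $K$ has the word $e \mapsto (\text{the middle element of } H_{(j, e)})$. In both configurations, for each of the two thresholds of block $j$ indexed by $K$, every digit of its position is the middle element of the corresponding set. The function $w_j$ takes the middle values outside $e_j$, so by \eqref{hidden} the words of these thresholds also consist of the middle values. Hence the three points of block $j$ indexed by $K$ are the same for $\pi$ and $\pi'$. Outside block $j$, only the points of the slot $a$ depend on a coordinate of block $j$, and $K$ has no index in this slot.

Finally, the links $x_\pi(a, 1)$ and $x_{\pi'}(a, 0)$ have the same box and the same word, and for both of them $\sigma$ is the middle element of $H_j$. The claim follows.
\end{proof}

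A scheme is free to keep different indices for the two samples of Lemma \ref{exchange}. Ramsey's theorem removes this freedom.

\begin{theorem}[Lower bound for arbitrary compression schemes]
\label{main}
For all integers $d \ge 10$ and $M \ge 1$ there is a class of VC dimension $d$ on a finite domain such that every sample compression scheme for it with $M$ tags has size at least
\[
\left\lfloor \frac{11d}{10} \right\rfloor.
\]
This holds even if the scheme has to be correct only on realizable samples of at most $12d/5$ examples.
\end{theorem}
\begin{proof}
Write $d = 10t + m$ as above and put
\[
k = 11t + m - 1, \qquad L = 24t + 2m \le 12d/5, \qquad c = 2^{LM(L + 1)^k}.
\]
Using Lemma \ref{ramsey}, we choose in this order
\[
n = R(3t, c), \qquad q = R\big(6tn,\ c^{n^{6t}}\big), \qquad N = R\big(3t|E| + m,\ c^{n^{6t}q^{12tn}}\big).
\]
This is possible since $E$ depends only on $n$ and $q$. Suppose that $\F(d, n, q, N)$ has a scheme $(\kappa, \rho)$ of size $k$ with $M$ tags that is correct on all samples $S_\pi$. Each of these samples has $L$ examples.

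\emph{Step 1.} A \emph{message} $\mu$ is a sequence of at most $k$ indices together with a tag. There are at most $M(L + 1)^k$ messages. Given a configuration $\pi$, replace each index $(b, y)$ in $\mu$ with the example $(x_\pi(b, y), y)$ and apply $\rho$. Denote the resulting function by $h_{\pi, \mu}$. The \emph{table} of $\pi$ is the binary array with the entries
\[
h_{\pi, \mu}\big(x_\pi(b, y)\big),
\]
which has a row for each message $\mu$ and a column for each index $(b, y)$. There are at most $c$ possible tables.

\emph{Step 2.} We find three-element sets $H_\alpha$ such that all configurations in the corresponding set $\Pi$ have the same table. A configuration has three parts: the pairs at the $3t$ level coordinates, the pairs at the $6tn$ digit coordinates, and the pairs at the $3t|E| + m$ remaining coordinates. There are at most $n^{6t}$ choices for the first part and at most $q^{12tn}$ choices for the second.

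Color each choice of the third part by the function that maps the first two parts to the table. By the choice of $N$, there are sets $H_\alpha$ for the key and singleton coordinates within which the table does not depend on the third part. With the third part restricted to these sets, color each choice of the second part by the function that maps the first part to the table. By the choice of $q$, there are sets $H_\alpha$ for the digit coordinates within which the table does not depend on the second part either. With both restrictions in force, color each choice of the first part by the table. By the choice of $n$, there are sets $H_\alpha$ for the level coordinates within which the table is constant.

\emph{Step 3.} Take any $\pi_0 \in \Pi$, and let $\mu$ be the message that describes $\kappa(S_{\pi_0})$. The function $h_{\pi_0, \mu}$ is consistent with $S_{\pi_0}$, so the row $\mu$ of the table has the entry $y$ in every column $(b, y)$. By Step 2, it follows that $h_{\pi, \mu}$ is consistent with $S_\pi$ for \emph{every} $\pi \in \Pi$.

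Apply Lemma \ref{exchange} to the set of indices that occur in $\mu$, and let $\pi$, $\pi'$ and $a$ be as in that lemma. The reconstruction function receives the same input for $\pi$ and for $\pi'$, so $h_{\pi, \mu} = h_{\pi', \mu}$. Hence
\[
1 = h_{\pi, \mu}\big(x_\pi(a, 1)\big) = h_{\pi', \mu}\big(x_{\pi'}(a, 0)\big) = 0.
\]
This contradiction finishes the proof.
\end{proof}

\section{Applications and comparisons}
\label{applications}

\subsubsection*{The exact form of the conjecture}
Recall that a class on a finite domain is \emph{maximal} if adding any classifier to it increases its VC dimension. Floyd and Warmuth \cite{Floyd95} obtained schemes of size $d$ for the classes that attain the Sauer bound, and left the case of maximal classes open.

\begin{corollary}
For every $d \ge 10$ there is a maximal class of VC dimension $d$ on a finite domain that has no labeled sample compression scheme of size $d$.
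\end{corollary}
\begin{proof}
Take the class of Theorem \ref{main} with $M = 1$ and add classifiers to it as long as the VC dimension stays equal to $d$. A scheme for the resulting class is also a scheme for the initial one, and $\lfloor 11d/10 \rfloor > d$.
\end{proof}

\subsubsection*{Arbitrary finite side information}
A finite class can be compressed with no examples at all if the number of tags is large enough, so the class in Theorem \ref{main} has to depend on $M$. For countable classes this dependence can be removed.

\begin{corollary}
\label{countable}
For every $d \ge 10$ there is a countable class of VC dimension $d$ on a countable domain such that every sample compression scheme for it, with any finite number of tags, has size at least $\lfloor 11d/10 \rfloor$.
\end{corollary}
\begin{proof}
For $M \ge 1$ let $\F_M$ be the class from the proof of Theorem \ref{main}. Place these classes on disjoint domains, extend every classifier by zero, and take the union. A shattered set can be labeled by ones, so it lies in the domain of a single $\F_M$. Since $\F_M$ contains the zero function, this set is shattered by $\F_M$. Thus, the union has VC dimension $d$. A scheme for the union with $M$ tags restricts to a scheme for $\F_M$ with $M$ tags.
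\end{proof}

\subsubsection*{Earlier lower bounds}
P\'alv\"olgyi and Tardos \cite{Palvolgyi20} found a class of VC dimension $2$ with no \emph{unlabeled} scheme of size $2$, which disproved a conjecture of Kuzmin and Warmuth \cite{Kuzmin07}. Since the labels of $k$ examples can be stored in $2^k$ tags, the difference between labeled and unlabeled schemes disappears in the setting of Corollary \ref{countable}.

Much larger gaps are known under other restrictions. Benevides et al.\ \cite{Benevides26} show that stable schemes may need size of order $d^2$, but their classes have unrestricted schemes of size $d$. Hanneke and Shaeiri \cite{HannekeShaeiri26} show that proper schemes may need size $2^{\Omega(d)}$, even with side information. All labels in their hard samples are zero, so an improper scheme handles these samples without keeping any examples. For partial classes \cite{Alon21} and for multiclass problems \cite{Pabbaraju24} bounded schemes need not exist at all. By \cite{MoranYehudayoff16}, this cannot happen for binary classes of finite VC dimension.

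\subsubsection*{Origins of the construction}
Two of our devices are adapted from \cite{HannekeShaeiri26}, which is the closest earlier work in terms of technique. The first is a point that displays all letters of a secret word except some prescribed ones. It appears here in the sets $D(x)$. The second is a pair of sequences truncated in opposite directions, so that a gain of precision in one is a loss of precision in the other. Our boxes are an arithmetic version of it. The use of a directed triangle was suggested by the observation of Sands, Sauer and Woodrow \cite{Sands82} that a tournament whose arcs have two colors always has a vertex reachable from all others by monochromatic paths, while a triangle with three colors does not. Making a reconstruction rule homogeneous by Ramsey's theorem is a standard argument. The new part is the cyclic system of links, which costs every scheme two examples and adds only one to the VC dimension.

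\subsubsection*{The linear form of the conjecture}
We do not obtain a superlinear lower bound, and our samples cannot give one. Indeed, every $S_\pi$ can be recovered from $11t + m$ examples. It is enough to keep the example labeled $1$ in each basic slot and in two link slots of each copy of $\G$, since these two links reveal all three levels. Thus, in the worst case over classes of VC dimension $d \ge 10$, the smallest size of a labeled scheme is now known to lie between $\lfloor 11d/10 \rfloor$ and $O(d^2)$. We also do not know whether the exact form of the conjecture fails for some $2 \le d \le 9$.

\begin{thebibliography}{00}
\bibitem{Alon21} \emph{N. Alon, S. Hanneke, R. Holzman, S. Moran.} A theory of PAC learnability of partial concept classes. In Proceedings of the 62nd Symposium on Foundations of Computer Science, 2021.
\bibitem{BenDavid98} \emph{S. Ben-David, A. Litman.} Combinatorial variability of Vapnik--Chervonenkis classes with applications to sample compression schemes. Discrete Applied Mathematics, 86(1):3--25, 1998.
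\bibitem{Benevides26} \emph{F. Benevides, A. da Cunha, A. Ibiapina, R. Fernandes Moura.} Quadratic lower bounds for recursive teaching, no-clash teaching and stable sample compression. arXiv:2612.21318, 2026.
\bibitem{Bousquet20} \emph{O. Bousquet, S. Hanneke, S. Moran, N. Zhivotovskiy.} Proper learning, Helly number, and an optimal SVM bound. In Proceedings of the 33rd Conference on Learning Theory, 582--609, 2020.
\bibitem{Cai26} \emph{Y. Cai, V. Gupta, Y. Jiang, C. Liaw, A. Mehta, S. Moran, G. Velegkas, D. Wang, M. K. Warmuth.} Near-quadratic sample compression for all VC classes. arXiv:2611.25011, 2026.
\bibitem{Floyd95} \emph{S. Floyd, M. K. Warmuth.} Sample compression, learnability, and the Vapnik--Chervonenkis dimension. Machine Learning, 21:269--304, 1995.
\bibitem{Graham90} \emph{R. L. Graham, B. L. Rothschild, J. H. Spencer.} Ramsey Theory. Second edition, Wiley, 1990.
\bibitem{HannekeShaeiri26} \emph{S. Hanneke, A. Shaeiri.} Proper sample compression requires exponential size. arXiv:2612.44200, 2026.
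\bibitem{Helmbold90} \emph{D. Helmbold, R. Sloan, M. K. Warmuth.} Learning nested differences of intersection-closed concept classes. Machine Learning, 5:165--196, 1990.
\bibitem{Kuzmin07} \emph{D. Kuzmin, M. K. Warmuth.} Unlabeled compression schemes for maximum classes. Journal of Machine Learning Research, 8:2047--2081, 2007.
\bibitem{Littlestone86} \emph{N. Littlestone, M. K. Warmuth.} Relating data compression and learnability. Manuscript, University of California, Santa Cruz, 1986.
\bibitem{MoranWarmuth16} \emph{S. Moran, M. K. Warmuth.} Labeled compression schemes for extremal classes. In Proceedings of the 27th Conference on Algorithmic Learning Theory, 2016.
\bibitem{MoranYehudayoff16} \emph{S. Moran, A. Yehudayoff.} Sample compression schemes for VC classes. Journal of the ACM, 63(3), 2016.
\bibitem{Pabbaraju24} \emph{C. Pabbaraju.} Multiclass learnability does not imply sample compression. In Proceedings of the 35th Conference on Algorithmic Learning Theory, 2024.
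\bibitem{Palvolgyi20} \emph{D. P\'alv\"olgyi, G. Tardos.} Unlabeled compression schemes exceeding the VC-dimension. Discrete Applied Mathematics, 276:102--107, 2020.
\bibitem{Sands82} \emph{B. Sands, N. Sauer, R. Woodrow.} On monochromatic paths in edge-coloured digraphs. Journal of Combinatorial Theory, Series B, 33(3):271--275, 1982.
\bibitem{Warmuth03} \emph{M. K. Warmuth.} Compressing to VC dimension many points. In Proceedings of the 16th Conference on Learning Theory, 743--744, 2003.
\bibitem{Zhivotovskiy17} \emph{N. Zhivotovskiy.} Optimal learning via local entropies and sample compression. In Proceedings of the 30th Conference on Learning Theory, 2017.
\end{thebibliography}
\end{document}
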